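# The Cuntz Splice is not analytic

Claude

*Autonomous unpublished manuscript*

**Abstract.** A Cuntz–Krieger algebra has a dense \*-subalgebra of real-analytic elements, which is closed under holomorphic functional calculus. We prove that, in the simple case, the stable isomorphism class of this subalgebra is a complete invariant of flow equivalence. In particular, $\mathcal O_2$ carries an exotic analytic structure, and its Cuntz Splice cannot be implemented by closed formulas.

## 1. Introduction

Let $E$ be a finite irreducible graph with adjacency matrix $A_E$, and put $d_E=\det(1-A_E)$. By Franks [12], the flow equivalence class of the edge shift of $E$ is determined by the cokernel of $1-A_E$ and the sign of $d_E$. By Rørdam [17], the stabilized Cuntz–Krieger algebra $C^*(E)\otimes\mathbb K$ remembers the cokernel and forgets the sign. The graph move responsible for this loss is the *Cuntz Splice*. Bentmann [3] proved that it preserves the stable isomorphism class of purely infinite graph algebras with finitely many ideals. Eilers, Restorff, Ruiz and Sørensen [10] proved this for all graphs, and it is a basic ingredient of their classification [11].

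The moves that generate flow equivalence are implemented by polynomials in the generators. The Cuntz Splice is implemented by approximation arguments, even in the basic case $\mathcal O_2\cong\mathcal O_{2-}$. One would like to know whether this is unavoidable.

Some obstructions are known. Matsumoto and Matui [15] showed that an isomorphism $\mathcal O_2\cong\mathcal O_{2-}$ cannot preserve the diagonal subalgebras. Johansen and Sørensen [13] deduced that it cannot be given in both directions by polynomials with integer coefficients, because such isomorphisms preserve the diagonals automatically. That argument does not apply to complex coefficients; see [7] for a survey of the algebraic problem. Bilich and Dor-On [4] recently obtained rigidity without the diagonal, for polynomial isomorphisms that preserve the grading.

In this article we allow infinite series, and we assume nothing about diagonals or gradings. We consider the algebra $\mathcal A(E)\subseteq C^*(E)$ of series $\sum c_{\mu\nu}s_\mu s_\nu^*$ whose coefficient matrices decay exponentially in trace norm, at an arbitrarily slow rate. For a single loop, this is the algebra of real-analytic functions on the circle. In general it is closed under holomorphic functional calculus, so it has the same K-theory as $C^*(E)$. It has many non-polynomial automorphisms, such as conjugation by exponentials and Voiculescu's Möbius transformations of $\mathcal O_n$ [18].

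Our main result, Theorem 5.4, states that for irreducible graphs
$$M_\infty(\mathcal A(E))\cong M_\infty(\mathcal A(F))\text{ as }{*}\text{-algebras}\iff E\text{ and }F\text{ are flow equivalent.}$$
Thus $\mathcal O_2$ and $\mathcal O_{2-}$ behave like two manifolds that are homeomorphic but not analytically diffeomorphic. As a consequence, no pair of mutually inverse isomorphisms between them can be written down using algebraic operations, inverses, exponentials, square roots of positive invertible elements, or Riesz projections. The Leavitt path \*-algebra over $\mathbb C$ is covered as a special case. We make no claim about isomorphisms that are only $C^\infty$, or that do not preserve the involution.

Here is the idea of the proof. The transfer operator $J_E(x)=\sum_es_e^*xs_e$ acts on $\mathcal A(E)$, and its spectrum outside the unit disc is that of $A_E$. So the sign of $d_E$ counts, modulo two, the parameters $w\in(0,1)$ at which $1-wJ_E$ is singular. An analytic isomorphism has an invertible Jacobian $D$ with $1-J_E=(1-J_F)D$. The operators at $w=1$ are not Fredholm, but the involution pairs off their singular parts. This lets us express $d_E/d_F$ as a sign attached to $D$. That sign is constant along Cuntz's homotopy from the identity to a shift endomorphism [8], and at the end of the homotopy it is a fourth power.

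Section 2 introduces the analytic elements, and Section 3 treats the Jacobian and the sign. Section 4 proves the theorem when all entries of $A_F$ are even. Section 5 reduces the general case to that one.

## 2. Analytic elements of graph C\*-algebras

All graphs are finite. Standard facts on graph algebras can be found in [16], where the edges have the opposite direction.

**Definition 2.1** (Graph notions). Let $E=(E^0,E^1,r,s)$ be a graph, and let $E^m$ be its set of paths of length $m$. We call $E$ *irreducible* if $A_E$ is a non-zero irreducible matrix and not a permutation matrix. We call $E$ *even* if all entries of $A_E$ are even.

The algebra $C^*(E)$ is universal for orthogonal projections $p_v$ and partial isometries $s_e$ with $s_e^*s_f=\delta_{ef}p_{r(e)}$, and $p_v=\sum_{s(e)=v}s_es_e^*$ whenever $v$ is not a sink. The elements of the \*-subalgebra $L(E)$ that they generate are called *polynomials*. The monomial $s_\mu s_\nu^*$ has *degree* $|\mu|-|\nu|$.

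A *row* is a finite tuple $a=(a_i)$ of operators, with norm $\|a\|=\|\sum a_ia_i^*\|^{1/2}$. For a word $\mu$ in the indices, $a_\mu$ is the corresponding product. We write $a^k=(a_\mu)_{|\mu|=k}$. The row norm is submultiplicative.

**Definition 2.2** (Analytic elements). For $\xi\in\ell^2(E^m)$ put $s_\xi=\sum\xi_\mu s_\mu$, so that $\|s_\xi\|\le\|\xi\|$. An *atom of bidegree $(m,n)$* is an element $s_\xi s_\zeta^*$ with $\xi\in\ell^2(E^m)$ and $\zeta\in\ell^2(E^n)$ of norm at most $1$.

Let $\alpha,\beta\ge0$ with $\alpha+\beta>0$. The space $\mathcal A_{\alpha,\beta}(E)\subseteq C^*(E)$ consists of the sums $\sum c_ix_i$, with $x_i$ an atom of bidegree $(m_i,n_i)$, for which
$$\sum|c_i|e^{\alpha m_i+\beta n_i}<\infty.$$
It is normed by the infimum of these numbers. We put $\mathcal A_\epsilon=\mathcal A_{\epsilon,\epsilon}$ and $\mathcal A(E)=\bigcup_{\epsilon>0}\mathcal A_\epsilon(E)$.

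A product of atoms is an atom whose bidegree is at most the sum of the bidegrees. Hence $\mathcal A_{\alpha,\beta}$ is a Banach algebra.

We call a linear map between such unions of Banach spaces *continuous* if for each $\epsilon$ it maps $\mathcal A_\epsilon$ boundedly into some $\mathcal A_\eta$. A family of maps over a compact interval is *continuous* if for each $\epsilon$ it is a strongly continuous family of bounded maps $\mathcal A_\epsilon\to\mathcal A_\eta$, for a single $\eta$.

Given integers $n_v\ge1$, attach to each vertex $v$ exactly $n_v-1$ new sources, each emitting one edge to $v$. Inspection of the atoms shows that the new graph $E_1$ satisfies
$$\mathcal A(E_1)=pM_\infty(\mathcal A(E))p,\qquad p=\bigoplus_vp_v^{\oplus n_v},\qquad d_{E_1}=d_E.\tag{2.3}$$

We use the basis of $L(E)$ from [1]. Choose a *special* outgoing edge at each vertex that is not a sink. A monomial $s_\mu s_\nu^*$ with $r(\mu)=r(\nu)$ is *reduced* unless $\mu$ and $\nu$ end in the same special edge. Let $B_{mn}$ be the span of the reduced monomials with $|\mu|=m$ and $|\nu|=n$, normed by the trace norm $\|\cdot\|_1$ of the coefficient matrix. We say that $B_{mn}$ has *depth* $\min(m,n)$.

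**Lemma 2.4.** *Up to equivalence of norms, $\mathcal A_{\alpha,\beta}$ is the $\ell^1$-direct sum of the spaces $B_{mn}$ with weights $e^{\alpha m+\beta n}$.*

*Proof.* The coefficient matrix of an atom has trace norm at most $1$. So does its non-reduced part, which is a compression to diagonal blocks. The Cuntz–Krieger relation rewrites this part as an element of $B_{mn}$ of norm at most $|E^1|$, plus an element of bidegree $(m-1,n-1)$ with coefficient matrix of trace norm at most $1$. By induction, an atom has components of norm at most $2+|E^1|$ in the spaces $B_{m-i,n-i}$. Summing a geometric series gives one inequality. The singular value decomposition gives the other.

To see that the coefficients are unique, represent $C^*(E)$ on the $\ell^2$-space of paths that are infinite or end in a sink. Let $s_\mu s_\nu^*$ be reduced, and let $\omega$ be the maximal path of special edges from $r(\mu)$. Consider the $(\mu\omega,\nu\omega)$ entry of the part of degree $|\mu|-|\nu|$ of a series of reduced monomials. It equals $c_{\mu\nu}$ plus coefficients of shorter monomials, since a longer contributing monomial would not be reduced. Now use induction. ∎

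From now on we use this $\ell^1$-norm. Let $N$ be the length operator on the Fock space $\mathcal F=\bigoplus_m\ell^2(E^m)$.

**Lemma 2.5.** (a) *For rows $a,b$, a trace class operator $x$ and a scalar array $\xi$ with $\ell^2$-norm $\|\xi\|$,*
$$\Big\|\sum\xi_{ij}a_ixb_j\Big\|_1\le\|\xi\|\|a\|\|b\|\|x\|_1,\qquad\Big\|\sum a_i^*xb_i\Big\|_1\le\|a\|\|b\|\|x\|_1.$$

(b) *For a block matrix $c=(c_{mn})$ on $\mathcal F$, $j\in\mathbb Z$ and $\kappa>0$,*
$$\sum_{m,n}e^{\alpha m+\beta n}\|c_{mn}\|_1\le C_\kappa\max_\pm e^{\mp\kappa j}\big\|e^{(\alpha\pm\kappa)N}c\,e^{(\beta\mp\kappa)N}\big\|_1,$$
*where $C_\kappa=\sum_{i\in\mathbb Z}e^{-\kappa|i|}$.*

*Proof.* (a) We may take $x=|f\rangle\langle g|$ with unit vectors $f,g$. The first operator is a product of three factors: the map $\delta_i\mapsto a_if$, of norm at most $\|a\|$; the matrix $\xi$; and the adjoint of $\delta_j\mapsto b_j^*g$, of Hilbert–Schmidt norm at most $\|b\|$. The second inequality is Cauchy–Schwarz.

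(b) Passing to a diagonal $m-n=i$ does not increase the trace norm, and the trace norm of a diagonal is the sum of the trace norms of its blocks. Use the upper sign for $i\ge j$ and the lower sign for $i<j$, and sum over $i$. ∎

The next estimate says that growth in the analytic norms is controlled by the C\*-norm.

**Proposition 2.6.** *Let $a$ be a row in $\mathcal A_{\epsilon_0}(E)$ with $\|a\|\le1$, and let $\delta>0$. There are $\epsilon,C>0$ such that*
$$\Big\|\sum_{|\mu|=k,\,|\nu|=l}\xi_{\mu\nu}\,a_\mu xa_\nu\Big\|\le Ce^{\delta(k+l)}\|\xi\|\,\|x\|\tag{2.7}$$
*holds in the norm of $\mathcal A_{\alpha,\beta}$ for all $\alpha,\beta\le\epsilon$ and all $k,l,\xi,x$. The constants can be chosen locally uniformly in $a$.*

*Proof.* Let $\mathcal T$ be the Toeplitz algebra on $\mathcal F$, generated by the vertex projections and the left creation operators $S_e$. Let $V_e$ be the right creation operators. Then $\Psi(y)=\sum V_eyV_e^*$ is a \*-homomorphism on $\mathcal T$. The map $\Gamma=\mathrm{id}-\Psi$ sends $S_\mu S_\nu^*$ to $|\mu\rangle\langle\nu|$ when $r(\mu)=r(\nu)$. So it sends a series to its coefficient matrix. Moreover,
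$$\Gamma(y_1\cdots y_q)=\sum_i\Psi(y_1\cdots y_{i-1})\,\Gamma(y_i)\,y_{i+1}\cdots y_q.\tag{2.8}$$

Lift $a$, atom by atom, to a row $\tilde a$ in $\mathcal T$. The kernel of $\mathcal T\to C^*(E)$ has an approximate unit of polynomial projections, so we can arrange that $\|\tilde a\|<e^{\delta/2}$. Choose $\epsilon\le\epsilon_0/2$ such that $\|e^{\gamma N}\tilde ae^{-\gamma N}\|<e^{\delta/2}$ for $|\gamma|\le2\epsilon$. These conditions survive a small perturbation of $a$.

We may assume that $x$ is an atom of bidegree $(m,n)$, with lift $\tilde x$. Put $y=\sum\xi_{\mu\nu}\tilde a_\mu\tilde x\tilde a_\nu$ and $(\alpha',\beta')=(\alpha\pm\epsilon,\beta\mp\epsilon)$. Expand $e^{\alpha'N}\Gamma(y)e^{\beta'N}$ by (2.8) and apply Lemma 2.5(a) to each term.

The factor $\tilde x$ contributes $e^{\alpha'(m-n)}$, $e^{\alpha'm+\beta'n}$ or $e^{\beta'(n-m)}$, according as it stands to the left of, inside, or to the right of $\Gamma$. Since $\alpha'+\beta'\ge0$, the middle number is the largest. Hence
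$$\|e^{\alpha'N}\Gamma(y)e^{\beta'N}\|_1\le C(k+l+1)e^{\delta(k+l)/2}\|\xi\|\,e^{\alpha'm+\beta'n}.$$
Now apply Lemma 2.5(b) with $\kappa=\epsilon$ and $j=m-n$. ∎

**Corollary 2.9.** (a) *A \*-homomorphism $C^*(E)\to C^*(F)$ that sends the generators into $\mathcal A(F)$ restricts to a continuous map $\mathcal A(E)\to\mathcal A(F)$.*

(b) *The algebras $M_n(\mathcal A(E))$ are closed under the holomorphic functional calculus of $M_n(C^*(E))$.*

*Proof.* For (a), apply (2.7) with $x=1$ to the images of the $s_e$.

For (b), we may take $n=1$ by (2.3). If $y\in\mathcal A(E)$ and $0<\|y\|<1$, then (2.7) for the one-element row $y/\|y\|$ shows that $\sum y^k$ converges in some $\mathcal A_\epsilon$. Since $\mathcal A(E)$ is dense, it is closed under inverses. By compactness, the resolvent along a contour is a continuous function with values in a single $\mathcal A_\epsilon$. So the Cauchy integral converges there. ∎

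It follows that \*-isomorphisms between such algebras extend to the C\*-algebras, and that equivalent analytic projections are equivalent by analytic partial isometries [5, §§3–4].

## 3. The Jacobian and the sign

An operator is *real* if it commutes with the involution. For a row $a$ we put $J_a(x)=\sum a_i^*xa_i$. When $a$ is the row of edge generators of $E$, we write $J_E$.

**Lemma 3.1.** *Let $E$ have no sinks and let $d_E\ne0$. The following hold on every $\mathcal A_{\alpha,\beta}(E)$.*

(a) *The operator $J=J_E$ is real and preserves degrees. It maps $B_{mn}$ contractively into $B_{m-1,n-1}$ for $m,n\ge1$, and it preserves the spaces $B_{m0}$ and $B_{0n}$. It acts on $B_{00}$ by the matrix $A_E^{\mathrm t}$, and it is power bounded modulo $B_{00}$.*

(b) *As $w\uparrow1$, the operators $\Pi^E_w=(1-w)(1-wJ)^{-1}$ converge strongly to a projection $\Pi^E=\Pi_1^E$ onto $\ker(1-J)$. This projection satisfies $\Pi^EJ=\Pi^E$, preserves degrees, and vanishes in degree $0$. Its range has depth $0$.*

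*Proof.* (a) For $m,n\ge1$, the operator $J$ takes the partial trace over the first edge. On $B_{m0}$ with $m\ge1$, it discards the non-closed paths and rotates the closed ones. This is contractive for the $\ell^2$-norm, which agrees with the norm of $B_{m0}$ up to a factor $|E^0|^{1/2}$. Finally, $J(p_v)=\sum_uA_E(v,u)p_u$.

(b) By (a) and since $d_E\ne0$, the operators $\Pi_w^E$ are uniformly bounded near $w=1$. Every polynomial lies in a finite-dimensional $J$-invariant subspace, on which $\Pi_w^E$ is a bounded rational function of $w$. This gives convergence. The other claims follow from (a). ∎

**Assumption 3.2.** The graph $F$ is irreducible, has a loop, and satisfies $d_F\neq0$. The graph $E$ has no sinks. We are given a \*-isomorphism, by which we identify $\mathcal A=\mathcal A(F)=\mathcal A(E)$.

This assumption is in force until the end of Section 4. K-theory gives $|d_E|=|d_F|$. We write $s=(s_e)$ for the edge generators of $F$ and $t=(t_f)$ for those of $E$. Degrees, depths and norms refer to $F$ unless we say otherwise.

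By Corollary 2.9, the two notions of continuity on $\mathcal A$ agree. We fix $\delta_0\ge\delta_1\ge\delta_2>0$ such that all generators lie in $\mathcal A_{\delta_0}(E)\cap\mathcal A_{\delta_0}(F)$, and
$$\mathcal A_{\delta_i}(E)\subseteq\mathcal A_{\delta_{i+1}}(F),\qquad\mathcal A_{\delta_i}(F)\subseteq\mathcal A_{\delta_{i+1}}(E)\qquad(i=0,1).$$

Call a unital Banach $\mathcal A_{\delta_2}$-bimodule $X$ *tame* if (2.7) holds in $X$, with $\delta=\delta_1/2$, for the tuples $(s_e)$, $(t_f)$, $(s_e^*)$ and $(t_f^*)$. By Proposition 2.6 and the involution, $\mathcal A_{\alpha,\beta}$ is tame for small $\alpha,\beta$.

The next construction is a form of the calculus of one-forms modulo commutators in [9].

**Proposition 3.3.** *On every tame bimodule $X$ there is an invertible operator $D$ with*
$$1-J_E=(1-J_F)D.$$
*Both $D$ and $D^{-1}$ are given by norm convergent series of two-sided multiplications that do not depend on $X$. The operator $D$ is real when $X$ has an involution compatible with the actions.*

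*Proof.* For $a=s_\mu s_\nu^*$ and $x\in X$ we have
$$J_F^{|\mu|+1}(ax)=J_F(s_\nu^*xs_\mu)=J_F^{|\nu|+1}(xa).$$
So for a polynomial $a$ of degree $j$, the element
$$\Omega_F(a,x)=\sum_{0\le k<h+j}J_F^k(ax)-\sum_{0\le k<h}J_F^k(xa)\tag{3.4}$$
does not depend on the large integer $h$. Extend $\Omega_F$ linearly. Telescoping gives
$$(1-J_F)\Omega_F(a,x)=ax-xa,\qquad\sum_e\Omega_F(s_e,s_e^*x)=x,$$
and the Leibniz rule
$$\Omega_F(ab,x)=\Omega_F(a,bx)+\Omega_F(b,xa).$$

For an atom $a=s_\xi s_\zeta^*$ of bidegree $(m,n)$ we may take $h=n+1$. For $k<m$ we have $J_F^k(s_\xi y)=\sum_{|\mu|=k}\xi_{\mu\nu}s_\nu ys_\mu$. Tameness therefore gives
$$\|\Omega_F(a,x)\|\le C(m+n+2)e^{\delta_1(m+n)/2}\|x\|.$$
So $\Omega_F$ extends to $\mathcal A_{\delta_1}(F)\times X$. In the same way we obtain $\Omega_E$ on $\mathcal A_{\delta_1}(E)\times X$. Define
$$Dx=\sum_f\Omega_F(t_f,t_f^*x),\qquad D'x=\sum_e\Omega_E(s_e,s_e^*x).$$
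Then $(1-J_F)D=1-J_E$. Reality follows from $\Omega_F(a,x)^*=-\Omega_F(a^*,x^*)$ and the Leibniz rule for $\sum t_ft_f^*=1$.

The map $\omega=\Omega_F-D\Omega_E$ obeys the Leibniz rule on $L(E)$, and $\sum_f\omega(t_f,t_f^*x)=0$ for all $x$. We claim that $\omega$ vanishes on the generators. Let $p_u$ be the vertex projections of $E$, and let $x=p_uxp_{u'}$.

* The Leibniz rule gives $\omega(p_v,x)=0$ unless $u\ne u'$ and $v\in\{u,u'\}$. In that case $\omega(p_{u'},x)=-\omega(p_u,x)$, and $t_f=p_{s(f)}t_f$ gives $\omega(p_u,x)=\sum_f\omega(t_f,t_f^*x)=0$.
* Hence $\omega(t_f,y)=\sum_g\omega(t_g,t_g^*t_fy)=0$ for all $y$.
* Finally, $\omega(t_f^*,y)=\sum_g\omega(t_gt_g^*,yt_f^*)=\omega(1,yt_f^*)=0$.

So $\Omega_F=D\Omega_E$ on $L(E)$, and by continuity on $\mathcal A_{\delta_0}(E)\supseteq L(F)$. This gives $DD'=1$. By symmetry, $D'D=1$. ∎

Write $a^{[\gamma]}$ for the result of multiplying the part of degree $j$ of $a$ by $e^{-\gamma j}$. This defines a homomorphism $\mathcal A_{|\gamma|}\to C^*(F)$. The next result says that long words in the $t_f$ have mostly positive degree.

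**Proposition 3.5.** *For all sufficiently small $\epsilon>0$, we have $\|(t^k)^{[\epsilon]}\|\to0$ as $k\to\infty$.*

*Proof.* Let $\ell$ be a loop of $F$. Represent $C^*(F)$ on the $\ell^2$-space $\mathcal H$ of the infinite paths $\mu\ell^\infty$, and let $N$ multiply such a path by the least possible $|\mu|$. Each $s_e$ raises $N$ by one, except that $s_\ell$ fixes the basis vector $\ell^\infty$.

We use two bimodules. The first is
$$\mathcal L_\epsilon=\{x:\|e^{\epsilon N}xe^{\epsilon N}\|_1<\infty\}.$$
The second is the trace class $\mathcal L$ with the twisted actions $a^{[-\epsilon]}xb^{[\epsilon]}$. As $\epsilon\to0$, the row norms of $e^{\pm\epsilon N}te^{\mp\epsilon N}$ and $t^{[\pm\epsilon]}$ tend to $1$, and likewise for $s$. By Lemma 2.5(a), both bimodules are tame for small $\epsilon$.

On $\mathcal L_\epsilon$, the operator $J_F$ fixes the rank-one projection $P$ onto $\ell^\infty$. For a vector $f$ we have
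$$\sum_{|\mu|=k}\|e^{\epsilon N}s_\mu^*f\|^2\le\|e^{\epsilon N}f\|^2,\qquad\sum_{|\mu|=k}\|e^{\epsilon N}(1-P)s_\mu^*f\|^2\le e^{-2\epsilon k}\|e^{\epsilon N}f\|^2.$$
So $\|J_F^k\|\le2e^{-\epsilon k}$ modulo $\mathbb CP$, and $1-J_F$ is Fredholm of index $0$. By Proposition 3.3, so is $1-wJ_E$ for $w$ near $1$.

For $w<1$, this operator is injective, because $J_E$ is contractive for the trace norm. Hence it is invertible for $w<1$ near $1$. For positive $x$ we have $0\le w^kJ_E^kx\le(1-wJ_E)^{-1}x$. Thus $J_E$ has spectral radius at most $1$ on $\mathcal L_\epsilon$.

Put $b=t^{[\epsilon]}$. On $\mathcal L_\epsilon$ we have $\|J_E^k\|=\|e^{-\epsilon N}t^ke^{\epsilon N}\|^2$. The row on the right agrees with $b^k$ modulo compact operators, and $C^*(F)$ embeds in the Calkin algebra. So $\limsup\|b^k\|^{1/k}\le1$.

On the second bimodule, $J_F$ has norm at most $e^{-2\epsilon}$, and $J_E$ is $J_b$. By Proposition 3.3, $1-J_b$ is invertible on $\mathcal L$. So $\sum w^kJ_b^k$ stays bounded as $w\uparrow1$. With $\Phi(y)=\sum b_fyb_f^*$, this shows that $Y=\sum_k\Phi^k(1)$ is a bounded operator. Then
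$$\Phi(Y)=Y-1\le(1-\|Y\|^{-1})Y,$$
and so $\|b^k\|^2\le\|\Phi^k(Y)\|\to0$. ∎

We now define the sign. The principle is the one used to orient real Cauchy–Riemann operators: complex-linear maps count as positive.

Let $\mathcal V_j$, $j\in\mathbb Z$, be finite-dimensional normed spaces, with an isometric conjugate-linear involution that exchanges $\mathcal V_j$ and $\mathcal V_{-j}$. Let $\mathcal V^\eta$ be their $\ell^1$-sum with weights $e^{\eta|j|}$, and put $\mathcal V=\bigcup_{\eta>0}\mathcal V^\eta$. The inclusions between different spaces $\mathcal V^\eta$ are compact.

An operator on $\mathcal V$ is *smoothing* if it maps every $\mathcal V^\eta$, $\eta>0$, boundedly into one fixed $\mathcal V^\epsilon$ with $\epsilon>0$. The smoothing operators form an ideal in the algebra of continuous operators.

Let $K$ be real and smoothing, with $1+K$ injective. Then $1+K$ is invertible. Put $\deg(1+K)=(-1)^\nu$, where $\nu$ is the total algebraic multiplicity of its negative eigenvalues. This is the Leray–Schauder degree [14] on the self-adjoint part of $\mathcal V^\eta$, for any small $\eta$. It is multiplicative, locally constant in operator norm, and invariant under conjugation.

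**Definition 3.6** (Sign). A real continuous operator is *split* if it preserves the parts of positive and of negative degree and is the identity on $\mathcal V_0$. Let $\mathcal G$ be the set of real, continuously invertible operators on $\mathcal V$ that are split modulo smoothing operators. For $T\in\mathcal G$, choose an invertible split operator $T'$ with $T'-T$ smoothing, and put
$$\operatorname{sgn}T=\deg(T^{-1}T').$$

**Lemma 3.7.** (a) *The set $\mathcal G$ is a group, and $\operatorname{sgn}\colon\mathcal G\to\{\pm1\}$ is a well-defined homomorphism.*

(b) *Let $T_r\in\mathcal G$, with $r$ in a compact interval, and assume that the family $T_r^{-1}$ is continuous. Assume that $T_r+K_r$ is split, where $K_r\colon\mathcal V^\eta\to\mathcal V^\epsilon$ is norm continuous in $r$ for one $\epsilon>0$ and all $\eta>0$. Then $\operatorname{sgn}T_r$ is constant.*

(c) *Let $T_r$ be a family of real block matrices with continuous entries, uniformly bounded on the $\ell^1$-sum with weights $e^{\epsilon\max(j,0)}$. Then $T_r$ is a continuous family on $\mathcal V$, and there are operators $K_r$ as in* (b).

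*Proof.* (a) A split operator of the form $T(1+K)$, with $K$ smoothing, has kernel and cokernel of the same finite dimension. By reality, so does its part of positive degree. Make this part invertible by a finite-rank correction, and apply the conjugate correction in negative degrees. This produces $T'$.

A split operator $1+K$ has degree $1$, since its two parts have the same negative eigenvalues. So the choice of $T'$ does not matter. The remaining claims follow from the properties of $\deg$.

(b) Near $r_0$, add a constant finite-rank correction to $K_r$ so that $T_{r_0}+K_{r_0}$ is invertible and still split. By compactness of the inclusions, $T_r^{-1}K_r$ is a norm continuous family of compact operators on some $\mathcal V^\eta$. So $\deg(1+T_r^{-1}K_r)$ is constant near $r_0$.

(c) By reality, $T_r$ is also uniformly bounded for the weights $e^{\epsilon\max(-j,0)}$. Hölder's inequality, applied to each column, gives a uniform bound on $\mathcal V^\eta$ for $\eta\le\epsilon/2$.

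Let $T_r+K_r$ be the split operator that keeps the positive-to-positive and negative-to-negative blocks of $T_r$. Each remaining block is uniformly bounded as a map $\mathcal V^0\to\mathcal V^\epsilon$, by one of the two weighted bounds. By compactness of the inclusions, $K_r\colon\mathcal V^\eta\to\mathcal V^{\epsilon/2}$ is norm continuous. ∎

## 4. The even case

**Theorem 4.1.** *Under Assumption 3.2, if $F$ is even, then $d_E=d_F$.*

*Proof.* **Step 1: a homotopy of bimodules.** Label the edges of $F$ as $(i,g)$ with $i\in\{0,1\}$, where $(0,g)$ and $(1,g)$ are parallel. Put
$$e_{ij}=\sum_gs_{(i,g)}s_{(j,g)}^*,\qquad u=\sum_{i,j,g}s_{(i,g)}\,e_{ji}\,s_{(j,g)}^*.$$
The $e_{ij}$ are unital $2\times2$ matrix units. The element $u$ is the self-adjoint unitary that exchanges the labels $i$ of the first two edges of a path. It commutes with the vertex projections of $F$.

Following [8], put $u_\tau=\frac12(1+u)+\frac12e^{\pi i\tau}(1-u)$ for $\tau\in[0,1]$. Define degree-preserving unital endomorphisms by $\lambda_\tau(s_e)=u_\tau s_e$. Since $\lambda_1(s_{(j,g)})=\sum_is_{(i,g)}e_{ji}$, the range of $\lambda_1$ commutes with all the $e_{ij}$.

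By Proposition 2.6, the family $\lambda_\tau$ is continuous. Apply that proposition also to the rows $\lambda_\tau(t)$. We can then fix $\epsilon\le\delta_2$ with the following properties.

* Proposition 3.5 holds for $\epsilon$.
* The maps $\lambda_\tau\colon\mathcal A_{\delta_2}\to\mathcal A_{2\epsilon}$ form a strongly continuous family.
* For $\alpha,\beta\le\epsilon$, the space $\mathcal A_{\alpha,\beta}$, with both actions twisted by $\lambda_\tau$, is tame, uniformly in $\tau$.

We obtain norm continuous families $J_{E,\tau}$, $J_{F,\tau}$ and $D_\tau^{\pm1}$ on these spaces. We omit $\tau$ when it is $0$.

**Step 2: cutting off large depths.** Let $P_n$ be the projection onto depths greater than $n$. For a row $a$ in $\mathcal A_{2\epsilon}$ and $0<\kappa\le\epsilon$, we claim that
$$\lim_{n\to\infty}\|P_nJ_a\|\le C_\kappa\max_\pm\|a^{[\epsilon\pm\kappa]}\|\,\|a^{[\mp\kappa]}\|\quad\text{on }\mathcal A_{\epsilon,0}.\tag{4.2}$$

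Both sides are continuous in $a$, so we may assume that $a$ is polynomial, with polynomial lift $\tilde a$ to $\mathcal T$. Then $J_a$ changes depths by a bounded amount. In large depth it does not touch the last edges of a monomial, so it acts on coefficient matrices by $c\mapsto\sum\tilde a_i^*c\,\tilde a_i$. On long paths, the row norm of $e^{-\gamma N}\tilde ae^{\gamma N}$ is asymptotically at most $\|a^{[\gamma]}\|$. Now (4.2) follows from the two parts of Lemma 2.5.

By Proposition 3.5, there are $k_0$ and $\kappa$ with
$$\|(t^{k_0})^{[\epsilon\pm\kappa]}\|<\tfrac12,\qquad\|(t^{k_0})^{[\mp\kappa]}\|<\tfrac32.$$
The same bounds hold for $\lambda_\tau(t)$. So for a large multiple $k$ of $k_0$ and all large $n$, we have $\|P_nJ_{E,\tau}^k\|<\frac12$. By compactness, this holds uniformly in $\tau$.

Let $\chi$ multiply by the function of depth that is $0$ up to $n$, is $1$ from $2n$ on, and is linear in between. Polynomial approximation shows that $\|[\chi,J_{E,\tau}]\|\to0$ as $n\to\infty$, uniformly in $\tau$. Hence $\|(\chi J_{E,\tau})^k\|<1$ for all large $n$. We fix such an $n\ge2$; one further lower bound on it is imposed in Step 3. Then
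$$R_{w,\tau}=1-w\chi J_{E,\tau}\qquad(w,\tau\in[0,1])$$
is invertible on $\mathcal A_{\epsilon,0}$, with norm continuous inverse. By reality, the same holds on $\mathcal A_{0,\epsilon}$.

Let $\mathcal V\subseteq\mathcal A$ be the part of depth at most $2n$. Graded by degree, it is a space of the kind considered in Section 3. On it, the norm of $\mathcal A_{\epsilon,0}$ is equivalent to the weighted norm in Lemma 3.7(c). The Hölder argument of that lemma also shows that $R_w^{-1}\colon\mathcal V\to\mathcal A$ is a continuous family. All signs below are taken on $\mathcal V$.

**Step 3: counting eigenvalues.** The operator
$$U_w=(1-wJ_E)R_w^{-1}=1-w(1-\chi)J_ER_w^{-1}$$
preserves $\mathcal V$. We claim that, for $w\in[0,1)$ with $\det(1-wA_E)\ne0$,
$$U_w\in\mathcal G\quad\text{and}\quad\operatorname{sgn}U_w=\operatorname{sign}\det(1-wA_E).\tag{4.3}$$

Let $\pi$ be the Riesz projection of $J_E$, on the spaces $\mathcal A_\delta(E)$, for the spectrum outside the closed unit disc. By Lemma 3.1, its range is the sum of the corresponding generalized eigenspaces in the span of the vertex projections of $E$. Since $L(F)$ is dense, there is a real linear map $\iota\colon\operatorname{ran}\pi\to L(F)$ with $\pi\iota=1$. We take $n$ so large that $\iota$ has values in $\mathcal V$.

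Put $J'=J_E-\iota J_E\pi$. Then $\pi J'=0$, and $J'=J_E$ on $\ker\pi$. So $J'$ has spectral radius at most $1$ on $\mathcal A_\delta(E)$ for $\delta\le\delta_0$. Moreover,
$$U_w=(1-w\iota J_E\pi)\,U_w',\qquad U'_w=(1-wJ')R_w^{-1}.$$

For $w<1$, the inverse of $U_w'$ on $\mathcal V$ is $R_w(1-wJ')^{-1}$. Indeed, both operators are continuous, and both differ from the identity by maps into $\mathcal V$. Both composites fix the polynomials, because $(1-wJ')^{-1}$ maps polynomials into $\mathcal A_{\delta_0}(E)\subseteq\mathcal A_{\epsilon,0}$, where $R_w$ is invertible.

Lemma 3.7(c) applies to $U_w$, and $U'_w-U_w$ is a continuous family with values in the finite-dimensional space $\operatorname{ran}\iota$. By Lemma 3.7(b), $\operatorname{sgn}U'_w=\operatorname{sgn}U'_0=1$. The sign of $1-w\iota J_E\pi$ is that of $\prod(1-w\lambda)$, taken over the eigenvalues of $A_E$ with $|\lambda|>1$. The other eigenvalues contribute a positive factor to $\det(1-wA_E)$. This proves (4.3).

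The operator $1-wJ_F$ preserves $\mathcal V$ and degrees. When it is invertible, its sign is therefore that of its determinant on $\mathcal V_0$. By Lemma 3.1(a), this determinant is $\det(1-wA_F)$. So for $w<1$ close to $1$, the operator $T_w=(1-wJ_F)^{-1}U_w$ satisfies
$$\operatorname{sgn}T_w=d_E/d_F.\tag{4.4}$$

**Step 4: the limit $w\to1$.** Proposition 3.3 gives $1-wJ_E=(1-w)+w(1-J_F)D$, and a symmetric formula with $E$ and $F$ exchanged. Hence
$$T_w=\big(\Pi_w^F+(1-\Pi_w^F)D\big)R_w^{-1},\qquad T_w^{-1}=R_w\big(\Pi_w^E+(1-\Pi_w^E)D^{-1}\big).$$
By Lemma 3.1(b), both families extend continuously to $w=1$, and the first is uniformly bounded in the norm of $\mathcal A_{\epsilon,0}$. By Lemma 3.7, (4.4) holds for $w=1$ as well. With $\Pi=\Pi^F$ we have
$$T_1=G\,DR_1^{-1},\qquad G=1+\Pi(D^{-1}-1).$$
We show that both factors have sign $1$.

**Step 5: the factor $G$.** Let $\theta$ and $\vartheta$ multiply by the degree with respect to $F$ and $E$, respectively.

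Proposition 3.3 gives $\Pi J_E=\Pi$, so $\Pi\Pi^E=\Pi$. By symmetry, $\Pi^E\Pi=\Pi^E$. Since $\Pi^E$ commutes with $\vartheta$, it follows that
$$\Pi\varphi(\vartheta)\Pi=\Pi\varphi(\vartheta)\tag{4.5}$$
for every function $\varphi$ of polynomial growth. It also follows that $\Pi$ vanishes on $\ker\vartheta$.

Let $y\in\operatorname{ran}\Pi$ be a polynomial. By (3.4), we have $\Omega_F(y,1)=\theta y$ and $\Pi\Omega_E(y,1)=\Pi\vartheta y$. As $\Omega_F=D\Omega_E$, we obtain
$$\Pi D^{-1}\theta=\Pi\vartheta\quad\text{on }\operatorname{ran}\Pi.\tag{4.6}$$

For $r\in[0,1]$, put $\varphi_r(j)=r+(1-r)ij$ for $j\ne0$, and $\varphi_r(0)=1$. Then $|\varphi_r|\ge\frac12$, and the operators $\varphi_r(\theta)$ and $\varphi_r(\vartheta)$ are real. Define
$$G_r=1+(G-1)\big(1-r\varphi_r(\theta)^{-1}\big).$$
Then $G_0=G$ and $G_1=1$, and Lemma 3.7(c) applies to this family.

The operator $G_r$ is the identity modulo $\operatorname{ran}\Pi\subseteq\mathcal V$. On $\operatorname{ran}\Pi$ it equals $\Pi\varphi_r(\vartheta)\varphi_r(\theta)^{-1}$, by (4.6). By (4.5), it has the inverse $\varphi_r(\theta)\Pi\varphi_r(\vartheta)^{-1}$ there. So $G_r^{-1}$ exists and is a continuous family. Hence $\operatorname{sgn}G=1$.

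**Step 6: the factor $DR_1^{-1}$.** Consider the automorphisms
$$Z_\tau=R_{1,\tau}D_\tau^{-1}=(1-J_{F,\tau})+(1-\chi)J_{E,\tau}D_\tau^{-1}$$
of $\mathcal A_{\epsilon,0}$. We have $J_{F,\tau}(x)=J_F(u_\tau^*xu_\tau)$. Conjugation by $u_\tau$ preserves the part of depth at most $2$, and it acts isometrically on each $B_{mm'}$ of greater depth. So $J_{F,\tau}$ preserves the part of depth at most $2n$, and it has norm at most $e^{-\epsilon}$ on the quotient.

Therefore $Z_\tau$ preserves this part and is invertible on the quotient. Hence $Z_\tau^{-1}$ preserves it too. By Lemma 3.7, $Z_\tau\in\mathcal G$ and $\operatorname{sgn}Z_0=\operatorname{sgn}Z_1$.

Left and right multiplications by the $e_{ij}$ preserve $\mathcal V$ and degrees. They commute with $\chi$, $J_{E,1}$ and $D_1$, and hence with $Z_1$. Thus
$$\mathcal V=M_2(\mathbb C)\otimes e_{00}\mathcal Ve_{00},\qquad Z_1=1\otimes Z'.$$
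In a self-adjoint basis of $M_2(\mathbb C)$, the operator $Z_1$ is a direct sum of four copies of the real operator $Z'$. So $\operatorname{sgn}Z_1=(\operatorname{sgn}Z')^4=1$.

Since $T_1=GZ_0^{-1}$, equation (4.4) now gives $d_E/d_F=1$. ∎

## 5. The general case

Even graphs have odd determinant. To reach the other determinants, we perform the same surgery on both graphs, in the spirit of Cuntz's reduction to $\mathcal O_2$ in [17]. We first record the known results that we need.

**Theorem 5.1** ([12], [6]). *Two irreducible graphs $E$ and $F$ have flow equivalent edge shifts if and only if $\operatorname{coker}(1-A_E)\cong\operatorname{coker}(1-A_F)$ and $d_E=d_F$. In that case their groupoids are stably isomorphic, so $M_\infty(L(E))\cong M_\infty(L(F))$ as \*-algebras.*

By Corollary 2.9(a) and (2.3), any such \*-isomorphism extends to a \*-isomorphism $M_\infty(\mathcal A(E))\cong M_\infty(\mathcal A(F))$.

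**Lemma 5.2.** *Let $F$ be irreducible with $d_F\ne0$, let $E$ have no sinks, and let $M_\infty(\mathcal A(E))\cong M_\infty(\mathcal A(F))$ as \*-algebras. Then there is a pair $(E_1,F_1)$ that satisfies Assumption 3.2, with $d_{E_1}=d_E$ and $d_{F_1}=d_F$. If $d_F$ is odd, then $F_1$ can be chosen even.*

*Proof.* Choose a diagonal integer matrix of size at least $2$, with first entry $-1$, determinant $d_F$, and the same cokernel as $1-A_F$. Add $2k$ times its first column to the other columns. Then add twice the first row to the other rows.

For large $k$, the result is $1-A_{F_1}$, where all entries of $A_{F_1}$ are positive. They are all even if $d_F$ is odd. By Theorem 5.1, $\mathcal A(F_1)$ is a corner $qM_\infty(\mathcal A(E))q$.

The algebra $C^*(E)$ is purely infinite and simple. Its $K_0$-group is finite and generated by the classes of the vertices. So $q$ is equivalent to a projection $\bigoplus p_v^{\oplus n_v}$ with all $n_v\ge1$, by [8]. Now use (2.3). ∎

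**Lemma 5.3.** *Let $(E,F)$ satisfy Assumption 3.2, with $d_F$ even. Then there is another such pair $(E'',F'')$ with $d_{E''}/d_{F''}=d_E/d_F$, such that $d_{F''}$ has smaller $2$-adic valuation than $d_F$.*

*Proof.* Since $d_F$ is even, some entry $c=(1-A_F)^{-1}(v',v)$ has negative $2$-adic valuation. Let $F'$ be obtained from $F$ by adding a sink $z$ and an edge from $v$ to $z$.

The algebra $C^*(F')$ acts faithfully on the $\ell^2$-space $\mathcal H$ of paths ending at $z$. Let $N$ be the length operator on $\mathcal H$. Define $\mathcal L_\epsilon$ as in Proposition 3.5, with norm $\|x\|_\epsilon=\|e^{\epsilon N}xe^{\epsilon N}\|_1$. By Lemma 2.4, the map $\mathcal A(F')\to\mathcal A$ is surjective, with kernel $\mathcal I=\bigcup_{\epsilon>0}\mathcal L_\epsilon$.

*Lifting the generators.* By holomorphic functional calculus, the vertex projections of $E$ lift to mutually orthogonal projections $Q_u\in\mathcal A(F')$ that are orthogonal to $p_z$. Lift $t_f$ to $T_f\in Q_{s(f)}\mathcal A(F')Q_{r(f)}$. The row
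$$(T_f)_{s(f)=u}\colon\bigoplus_{s(f)=u}Q_{r(f)}\mathcal H\to Q_u\mathcal H$$
is unitary modulo $\mathcal I$. Let its index be $-n_u$.

Removing an analytic subprojection of rank $k_u$ from each $Q_u$ replaces the vector $n$ by $n+(A_E-1)k$. For $k=\sum_{l<h}A_E^l\mathbf1$, the change is $A_E^h\mathbf1-\mathbf1$. This tends to infinity with $h$, since every vertex connects to a cycle with an exit. So we may assume that all $n_u\ge1$.

Make the rows injective by finite-rank corrections from $\mathcal I$, and take their polar parts. They are now isometries. Their defect
$$q=\sum_u Q_u-\sum_fT_fT_f^*\in\mathcal I$$
has rank $n_u$ under $Q_u$.

*Removing stationary states.* Fix a small $\epsilon$. The row $e^{-\epsilon N}Te^{\epsilon N}$ lifts $t^{[\epsilon]}$. By Proposition 3.5, some power $b=e^{-\epsilon N}T^ke^{\epsilon N}$ has essential norm less than $\frac12$. So $\sum b_\mu b_\mu^*\le\frac12+Ce^{-2\epsilon N}$ for some $C$. This gives an inequality of Doeblin–Fortet type:
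$$\|J_T^kx\|_\epsilon\le\tfrac12\|x\|_\epsilon+C\operatorname{Tr}x\qquad(x\ge0).\tag{$*$}$$
Closed balls of $\mathcal L_\epsilon$ are compact in trace norm. By $(*)$, so is the set $\Sigma$ of positive $J_T$-invariant elements of $\mathcal L_\epsilon$ of trace $1$.

Suppose that $\sigma\in\Sigma$. It commutes with the $Q_u$, so its largest eigenvalue has a unit eigenvector $\beta$ in some $Q_u\mathcal H$. The projections $q_l=\sum_{|\mu|=l}T_\mu qT_\mu^*$ are mutually orthogonal, and $\sigma q_l=0$ for all $l$. Choose a unit vector $\alpha\in qQ_u\mathcal H$. Let $W\in1+\mathcal L_\epsilon$ be the reflection that exchanges $\alpha$ and $\beta$. The lifts $WT_f$ have all the properties obtained so far.

Let $\sigma'$ be a positive trace class operator that is invariant for the new lifts. Comparing traces gives $W\sigma'Wq=0$, so $\sigma'\beta=0$. Also $\operatorname{Tr}\sigma'q_l=\operatorname{Tr}\sigma'q_{l+1}$ for all $l$. These numbers are summable, so they vanish, and $\sigma'\alpha=0$. Hence $\sigma'$ is invariant for $J_T$ too.

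So the new set $\Sigma$ is contained in the old one, and its distance from $\sigma$ is at least the operator norm of $\sigma$. By compactness of the original set, these norms are bounded below and the process stops. We may thus assume that $\Sigma=\emptyset$.

*An isomorphism of extensions.* For positive $x\in\mathcal L_\epsilon$, the sequence $J_T^lx$ is bounded in $\mathcal L_\epsilon$ by $(*)$. Its traces decrease to $0$, since otherwise a limit point of its Cesàro means would give an element of $\Sigma$. By compactness, this convergence is uniform on the positive part of the unit ball. By $(*)$ again, $\|J_T^l\|\to0$ on $\mathcal L_\epsilon$. So there is $\rho<1$ with
$$\sum_{|\mu|=l}\|T_\mu^*f\|^2\le C\rho^l\|e^{\epsilon N}f\|^2.\tag{$**$}$$

Form $E'$ from $E$ by adding a sink $z$, then $n_u$ edges from each $u$ to $z$, and finally $\operatorname{rank}(1-p_z-\sum Q_u)$ sources with one edge to $z$ each. Extend the $T_f$ by rank-one operators from $\mathcal I$ to a Cuntz–Krieger $E'$-family in $\mathcal A(F')$, with the same projection $p_z$.

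By $(**)$, the paths of $E'$ that end at $z$ give an orthonormal basis of $\mathcal H$. Their length operator $N'$ has the property that $e^{\eta N'}e^{-\epsilon N}$ is bounded for some $\eta>0$. By interpolation, the same holds for every smaller $\epsilon>0$.

The resulting map $\mathcal A(E')\to\mathcal A(F')$ is injective by the Cuntz–Krieger uniqueness theorem. Its image contains $\mathcal I$ and maps onto $\mathcal A$. So it is an isomorphism, and it fixes $p_z$.

*Closing up the sink.* By [2, Theorem 7.1], every projection over $C^*(E')$ is equivalent to a direct sum of vertex projections. Hence $p_{v'}$ is analytically equivalent to some $\bigoplus_{u\in E'^0}p_u^{\oplus m_u}$. Let $F''$ be $F'$ with an edge from $z$ to $v'$. Let $E''$ be $E'$ with $m_u$ edges from $z$ to each $u$.

Both $C^*(E'')$ and $C^*(F'')$ are obtained from $C^*(E')=C^*(F')$ by universally adjoining an equivalence between $p_{v'}$ and $p_z$. So they are isomorphic, and each set of generators is analytic in the other. By Corollary 2.9(a), $\mathcal A(E'')\cong\mathcal A(F'')$.

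In $K_0(C^*(F'))\otimes\mathbb Q=\mathbb Q[p_z]$ we have $[p_{v'}]=c[p_z]$. Computing the same class in $E'$ gives
$$c=m_z+m^{\mathrm t}(1-A)^{-1}n.$$
Here $A$ is the adjacency matrix of $E'$ without $z$, the vector $n$ counts the edges to $z$, and $m=(m_u)_{u\neq z}$. Schur complements now give $d_{E''}=(1-c)d_E$ and $d_{F''}=(1-c)d_F$. The number $1-c$ has negative $2$-adic valuation, and $F''$ is irreducible and has a loop. ∎

**Theorem 5.4.** *For irreducible graphs $E$ and $F$, the following are equivalent.*

1. *The edge shifts of $E$ and $F$ are flow equivalent.*
2. *$M_\infty(L(E))\cong M_\infty(L(F))$ as complex \*-algebras.*
3. *$M_\infty(\mathcal A(E))\cong M_\infty(\mathcal A(F))$ as complex \*-algebras.*

*Proof.* We have seen that (1) implies (2) and that (2) implies (3).

Assume (3). Then the C\*-algebras are stably isomorphic, so $\operatorname{coker}(1-A_E)\cong\operatorname{coker}(1-A_F)$. By Theorem 5.1, it remains to prove that $d_E=d_F$. This is clear if the cokernels are infinite. Otherwise, Lemma 5.2 puts us under Assumption 3.2. Repeated use of Lemma 5.3 makes the determinants odd without changing their ratio. Lemma 5.2 then makes the second graph even, and Theorem 4.1 shows that the ratio is $1$. ∎

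Call an element of $M_\infty(C^*(E))$ *elementary* if it is obtained from the generators in finitely many steps, using the \*-algebra operations, forming matrices, taking matrix entries, and applying holomorphic functional calculus.

**Corollary 5.5.** *Let $E$ be irreducible with $d_E\neq0$, and let $E_-$ be a Cuntz Splice of $E$. Then $C^*(E)\otimes\mathbb K\cong C^*(E_-)\otimes\mathbb K$, but there is no such isomorphism $\phi$ for which $\phi$ and $\phi^{-1}$ both send the generators $s_e\otimes e_{ij}$ to elementary elements. Likewise, there is no isomorphism $\mathcal O_2\cong\mathcal O_{2-}$ that is elementary on the generators in both directions.*

*Proof.* The stable isomorphism is Rørdam's theorem [17]. By Corollary 2.9(b), elementary elements are analytic. By Corollary 2.9(a), an isomorphism as in the statement would therefore give condition (3) of Theorem 5.4. This is impossible, because $d_{E_-}=-d_E$. ∎
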